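\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\St}{{\mathbb S}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\id}{{\rm id}}
\newcommand{\demo}{\par\noindent{\it Proof.\/} \ }
\theoremstyle{plain}
\newtheorem{Th}{Theorem}[section]
\newtheorem{Le}{Lemma}[section]
\newtheorem{Pro}{Proposition}[section]
\newtheorem{Cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{Rem}{Remark}[section]

\title{Countable Lebesgue spectrum for smooth pseudo-rotations of the disc}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{pseudo-rotation, Lebesgue spectrum, zero entropy, renormalization}
\subjclass[2020]{37A30, 37C40, 37E30}

\begin{document}
\begin{abstract}
We construct $C^\infty$ area preserving diffeomorphisms of the disc, the sphere and the annulus that have zero topological entropy and countable Lebesgue spectrum. They are pseudo-rotations and limits of conjugates of one rigid rotation, yet they are spectrally isomorphic to a Bernoulli shift.

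\vskip.4cm\noindent\textsc{R\'esum\'e.}
Nous construisons des diff\'eomorphismes conservatifs de classe $C^\infty$ du disque, de la sph\`ere et de l'anneau, d'entropie topologique nulle et \`a spectre de Lebesgue d\'enombrable. Ce sont des pseudo-rotations, limites de conjugu\'es d'une m\^eme rotation.
\end{abstract}
\setcounter{section}{-1}
\maketitle

\section{Introduction}
Consider a $C^\infty$ diffeomorphism $f$ of the closed disc such that
\begin{description}
\item[(H1)] $f$ preserves the area and the orientation;
\item[(H2)] the topological entropy of $f$ is zero.
\end{description}
It defines the unitary operator $\phi\mapsto\phi\circ f$ on $L^2_0$, the space of square integrable functions of mean zero. One says that $f$ has {\it countable Lebesgue spectrum} if this operator is equivalent to the sum of infinitely many bilateral shifts. This is the spectrum of the Bernoulli shifts. We ask whether it is compatible with (H2).

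Without (H2), it occurs on every surface~\cite{K79}. On the torus, it occurs with zero entropy, by the theorem of Fayad, Forni and Kanigowski on area preserving flows~\cite{FFK}. On the three-torus, even simple Lebesgue spectrum has been announced~\cite{OAI}.

The disc is much more constrained. By the work of Franks and Handel (see \cite{FH,AFLXZ}), an ergodic $f$ satisfying (H1) and (H2) is a {\it pseudo-rotation}: it has a single periodic point. Weakly mixing pseudo-rotations were built in \cite{AK,FS}. If the rotation number is Diophantine, there are invariant circles~\cite{FKr}. If it is not a Brjuno number, a sequence of iterates tends to the identity \cite{Br,AFLXZ}, and the spectrum is singular. Fayad and Katok asked whether (H1) and (H2) allow mixing \cite[Problem 3.1]{FKa}. This was recently answered positively in~\cite{MP}, which is the closest earlier work.

Mixing means that the Fourier coefficients of the spectral measures tend to zero; these measures may still be singular. To our knowledge, it has remained open whether a map satisfying (H1) and (H2) can have any absolutely continuous spectrum. We show that it can have countable Lebesgue spectrum. This implies mixing. The proof does not use~\cite{MP}.

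Let us describe the mechanism informally. Let $q_n$ be the return times of the rotation. The phase space is nearly filled by a tower of height about $q_n$, and each column of the next tower consists of many passages through this one. For a rigid map, successive passages look alike, and their interference concentrates the spectral measures. We make these passages independent. This raises three difficulties.

First, a smooth perturbation that separates successive passages is extremely small, so it must be amplified. An amplifier is a map close to the identity in $C^0$ with a huge derivative. It is not small in $C^\infty$ and cannot be added to the dynamics. However, if an amplifier $G$ and its inverse are already present, one can put a tiny map $\tau$ between them and get $G^{-1}\tau G$. We write the amplifiers of each scale as short products of tiny maps and of such conjugates. Thus, only the first scale is not perturbative.

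Second, the mean of the amplified noise still produces interference. We reduce this mean by a random change of coordinates that makes the orbits wind.

Third, at each scale, some proportion of the orbits escapes the noise. For mixing, one would only need these proportions to tend to zero. For absolute continuity, we need them to be summable. So all the maps are explicit and come with bounds. We then show that the spectral densities of the towers converge in $L^1$.

Several ideas come from elsewhere. The renormalization is of the kind used by Yoccoz~\cite{Y}. Realizing a prescribed product as a return map goes back to Ruelle and Takens~\cite{RT}; see also~\cite{BGH}. Amplification by conjugation is the tool of the theory of distortion elements \cite{CF,Av}. Random towers are due to Ornstein~\cite{O}, and de la Rue~\cite{dlR} used randomness to get Lebesgue spectrum for induced maps. Our treatment of the multiplicity is close to the criterion of~\cite{FFK}.

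\section{The results}
\subsection{The main theorem}
Let $\St=\R\times[0,1]$ and $\A=\T\times[0,1]$, where $\T=\R/\Z$. Points are written $x=(t,r)$, and $R_a(t,r)=(t+a,r)$. We prove
\begin{Th}\label{main}
There exist an irrational number $\alpha_0$ and a $C^\infty$ area preserving diffeomorphism $f$ of $\A$ such that
\begin{enumerate}
\item $f$ is a $C^\infty$ limit of maps that are smoothly conjugate to $R_{\alpha_0}$ and equal to $R_{\alpha_0}$ near the boundary;
\item $f$ has no periodic point;
\item $f$ has countable Lebesgue spectrum.
\end{enumerate}
\end{Th}
\begin{Cor}
The disc, the sphere and the annulus carry $C^\infty$ area preserving diffeomorphisms with zero topological entropy and countable Lebesgue spectrum. These have respectively one, two and no periodic points.
\end{Cor}
\demo By point (1), $f-R_{\alpha_0}$ is flat at the boundary. So $f$ extends by $R_{\alpha_0}$ to a smooth map of the torus $\T\times\R/2\Z$ without periodic points. A $C^2$ diffeomorphism of a closed surface with positive topological entropy has periodic points~\cite{K80}. Hence $f$ and its topological factors have zero entropy. By flatness, the map $(t,r)\mapsto\sqrt r\,e^{2\pi it}$ carries $f$ to a smooth area preserving diffeomorphism of the disc, measurably isomorphic to $f$. For the sphere, one uses the longitude $2\pi t$ and the height $2r-1$.\qed

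\subsection{The parameters}\label{sec:par}
Let $N_n=(n+100)^2$, so that $\sum 1/N_n<\infty$. We take integers $k_n\to\infty$ with
\[
k_1=1,\qquad k_n\le k_{n+1}\le k_n+1,\qquad 330(k_n+2)^3\le N_n .
\]
Let $q_{-1}=0$, $q_0=1$, and let $q_1=M_0$ be a large integer. For $n\ge1$, set
\begin{gather*}
M_n=q_n^{10k_n},\qquad q_{n+1}=M_nq_n-q_{n-1},\qquad \varepsilon_n=M_n^{-1/2},\\
\ell_n=330k_n^3,\qquad J_n=16\ell_{n+1}+10 .
\end{gather*}
Consecutive $q_n$ are coprime. For $n\geq0$, define $\alpha_n\in(0,1)$ by the continued fraction $1/\alpha_n=M_n-\alpha_{n+1}$. Let $\beta_n=\alpha_0\cdots\alpha_{n-1}$. By induction,
\begin{equation}\label{beta}
1/\beta_n=q_n-\alpha_nq_{n-1}\quad\text{and}\quad\beta_n\in\Z+\alpha_0\Z .
\end{equation}
As $0<\beta_n\to0$, the number $\alpha_0$ is irrational.

The letter $C$ denotes absolute constants, and $C_k$ denotes constants depending only on $k$. When working at level $n\ge1$, we write $k,N,q,M,\alpha$ for $k_n,N_n,q_n,M_n,\alpha_n$. The letter $\Lambda$ then denotes any quantity bounded by $\exp(C_kN^{C_k})$. Only finitely many such expressions occur in the proof. We assume that
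\begin{description}
\item[(P)] at each level $n$, all these quantities satisfy $\Lambda\le q_n$.
\end{description}
This can be achieved. Indeed, whatever the sequence $(k_n)$, one has $\log q_n\ge10^{n-1}\log q_1$, whereas $C_kN_n^{C_k}$ grows polynomially in $n$ for fixed $k$. So one first takes $q_1$ so large that (P) holds for $k=1$ and all $n$, and then lets $k_n$ increase slowly enough.
\begin{Rem}
We only treat these rotation numbers. We do not claim the result for every Liouville number of Brjuno type.
\end{Rem}

\subsection{Notations}
Let $Q=[0,1)\times[0,1]$, which we identify with $\A$. Let $Q_\delta=[\delta,1-\delta]^2$ and $o=(\frac12,\frac12)$. We write $\lfloor x\rfloor$ for the integer part of the first coordinate of $x\in\St$. Products of maps are compositions. A map supported in the interior of $Q$ is extended periodically to $\St$.

We set $|w|_k=\|w-\id\|_{C^k}$. Assume that $|w|_k,|w'|_k\le1$, and that the derivatives of $h^{\pm1}$ of orders $1,\dots,k+1$ are bounded by $B\ge1$. The chain rule gives
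\begin{equation}\label{chain}
|ww'|_k\le C_k(|w|_k+|w'|_k),\qquad |hwh^{-1}|_k\le C_kB^{k+1}|w|_k .
\end{equation}

\subsection{The outline of the paper}
In section~\ref{sec:ret}, we realize a given product of maps as a return map. In section~\ref{sec:el}, we define the amplifiers, the noise and the random changes of coordinates. In section~\ref{sec:con}, we construct $f$ for every value of the random parameters. In section~\ref{sec:tow}, we describe its towers. In section~\ref{sec:sp}, we compute its spectrum for almost every value of the parameters.

\section{The return map}\label{sec:ret}
\subsection{Letters}
Let $\mathcal G$ be the group of smooth area preserving diffeomorphisms of $\St$ that commute with $R_1$ and are horizontal translations near each boundary line. The two translation numbers and the flux $\int_Q(t\circ w-t)$ define a homomorphism $\mathcal G\to\R^3$. Let $\mathcal H$ be its kernel. It contains the area preserving diffeomorphisms supported in the interior of $Q$.

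A {\it letter} is a smooth area preserving diffeomorphism of $\St$ that commutes with $R_1$ and is the identity near the segment $t=0$ or near the segment $t=\frac12$. Its {\it square} is $Q$ in the first case and $R_{1/2}Q$ in the second. A letter preserves its square. We shall use a standard fragmentation result.
\begin{Le}\label{frag}
There is $c>0$ such that each $w\in\mathcal H$ with $|w|_1\le c$ is a product $w''w'$ of two letters in $\mathcal H$ with the following properties, for all $k\ge1$. If $|w|_k\le1$, then $|w'|_k+|w''|_k\le C_k|w|_k$. If $w$ stays bounded in $C^k$, so do $w'$ and $w''$.
\end{Le}
\demo Write $w(t,r)=(T,\rho)$ and use $(t,\rho)$ as coordinates. The form $(r-\rho)dt+(T-t)d\rho$ is closed. Let $K$ be its primitive vanishing near $\rho=0$; it is periodic in $t$. Near $\rho=1$, it equals the constant $\int K_\rho\,dt\,d\rho$. This constant is zero, since the flux is $\int K_\rho(1+K_{t\rho})\,dt\,d\rho=\int K_\rho\,dt\,d\rho$.

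Fix a periodic function $\chi(t)$ equal to $0$ on $[-\frac18,\frac18]$ and to $1$ on $[\frac14,\frac34]$. Let $w'$ be the map generated by $\chi K$, and let $w''=w(w')^{-1}$. For small $c$, the map $w'$ is the identity for $|t|\le\frac18$, and $w''$ is the identity for $|t-\frac12|\le\frac18$. The bounds follow from the implicit function theorem, which compares $|w|_k$ with $\|K\|_{C^{k+1}}$.\qed

\subsection{The insertion of a word}
Let $\mathbf w=(w_1,\dots,w_J)$ be a {\it word}, i.e., a finite sequence of letters. Its product is $W=w_J\cdots w_1$. Let $1/\alpha=M-\alpha'$, where $0<\alpha'<1$ and $M\ge2J+2$ is an integer. Set
\[
\sigma(t,r)=(\alpha t,r),\qquad e_j=-2(J+1-j).
\]
Restrict $w_j$ to its square, conjugate it by $\sigma R_{e_j}$, and extend the result periodically, by the identity elsewhere. Call this map $\hat w_j$. The maps $\hat w_j$ have disjoint supports, contained in $\{-2J\alpha<t<-\alpha/2\}$ modulo $1$. The {\it insertion} of $\mathbf w$ is
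\[
F=R_\alpha U,\qquad U=\hat w_1\cdots\hat w_J .
\]
Define $\Sigma:\St\to\St$ by $\Sigma(R_jy)=F^j\sigma y$ for $y\in Q$ and $j\in\Z$. One has
\begin{Le}\label{ins}
The map $\Sigma$ is a diffeomorphism with Jacobian $\alpha$. It equals $\sigma$ for $0\le t<M-2J-1$, and
\begin{equation}\label{ren}
\Sigma R_1\Sigma^{-1}=F,\qquad \Sigma\,(WR_{\alpha'})\,\Sigma^{-1}=F^MR_{-1}.
\end{equation}
\end{Le}
\demo The map $U$ changes $t$ by less than $\alpha$ and preserves $\{t<0\}$. So $t$ increases from $-\infty$ to $+\infty$ along each orbit of $F$, and the orbit meets $\sigma Q$ exactly once. Moreover, $F=R_\alpha$ for $-\alpha/2\le t\le1-2J\alpha$. This gives all the statements except the last identity.

Use the coordinate $\sigma^{-1}R_{-1}x$, in which $\sigma y$ becomes $R_{\alpha'-M}y$. The orbit of this point advances by unit steps. It meets the translated square of each $w_j$ once, in the order $j=1,\dots,J$, and $w_j$ is applied there. Write $WR_{\alpha'}y=R_cy'$ with $y'\in Q$ and $c\in\Z$. As the letters commute with $R_1$, we get $F^{M-c}\sigma y=R_1\sigma y'$. Thus $\Sigma WR_{\alpha'}y=F^MR_{-1}\Sigma y$ on $Q$, and hence on $\St$.\qed

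\section{The elementary maps}\label{sec:el}
In this section, the level $n\geq1$ is fixed. We set $\eta=N^{-6}$ and $N'=N_{n+1}$.

\subsection{Truncated shears}
Let $\chi_N$ be equal to $1$ on $Q_{3/N}$ and supported in $Q_{2/N}$, with $\|\chi_N\|_{C^k}\le C_kN^k$. A {\it shear} $T$ is a map $(t+b(r),r)$ or $(t,r+b(t))$. It is the time one map of a Hamiltonian vanishing at $o$. Multiply this Hamiltonian by $\chi_N$, and denote the new time one map by $[T]$. It is a letter supported in $Q_{2/N}$. One has $[T]x=Tx$ if the segment from $x$ to $Tx$ lies in $Q_{3/N}$. Also,
\begin{equation}\label{cut}
|[T]^{\pm1}|_k\le C_kN^{k+1}\|b\|_{C^k([0,1])}
\end{equation}
whenever the right hand side is at most $1$.

\subsection{The amplifiers}
Let $L>1$ and $\lambda=L^{1/\ell_n}$. Fix a smooth $1$-periodic function $s$ such that
\[
|s|\le\tfrac12,\qquad \|s\|_{C^k}\le C_kN^{2k},\qquad s(u)=u\ \text{ for }|u|\le\tfrac12-N^{-2}.
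\]
For $|a|\le\lambda$, let $m$ be the least even integer with $m\ge N^3\max(|a|,1)$. Set $s_a(u)=\frac am s(mu)$. Then $\|s_a\|_{C^j}\le C_jN^{5j}\lambda^j$ for all $j$. On the plane, define
\begin{gather*}
X_a(t,r)=(t+s_a(r),r),\qquad Y_a(t,r)=(t,r+s_a(t)),\\
G=\big(Y_{1/\lambda-1}\,X_1\,Y_{\lambda-1}\,X_{-1/\lambda}\big)^{\ell_n}.
\end{gather*}
We call $G$ the {\it amplifier of gain $L$}. It commutes with the integer translations. We check
\begin{Le}\label{amp}
Every partial product in $G$ moves points by at most $2N^{-2}$. There is a set of \emph{regular} points in $Q$, containing $o$ and of area at least $1-16/N$, such that, for regular $x$,
\begin{equation}\label{lin}
G(x+v)=G(x)+(Lv_1,v_2/L)\quad\text{if }|v_1|\le\eta/L,\ |v_2|\le\eta .
\end{equation}
\end{Le}
\demo There are $4\ell_n\le4N$ shears, and $|s_a|\le N^{-3}/2$. This gives the first statement. Call $x$ regular if, at each step along its trajectory, the argument $mu$ of $s$ is within $\frac12-2N^{-2}$ of $\Z$. Each step excludes a set of area $4N^{-2}$. The point $o$ is fixed by all the shears and is regular, as $m$ is even.

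Where $s'=1$, the first one, two, three and four shears have the derivatives
\[
\begin{pmatrix}1&-\frac1\lambda\\0&1\end{pmatrix},\quad
\begin{pmatrix}1&-\frac1\lambda\\ \lambda-1&\frac1\lambda\end{pmatrix},\quad
\begin{pmatrix}\lambda&0\\ \lambda-1&\frac1\lambda\end{pmatrix},\quad
\begin{pmatrix}\lambda&0\\0&\frac1\lambda\end{pmatrix}.
\]
Argue by induction along the trajectories of $x$ and $x+v$. At the start of each group of four shears, they differ by at most $\eta/\lambda$ in $t$ and $\eta$ in $r$. By the above matrices, the four arguments $mu$ then differ by at most $4N^3\eta\le N^{-2}$. So the two trajectories use the same affine branches of $s$.\qed

\medskip
We use two amplifiers, $G_n^1$ and $G_n^2$, with the gains
\[
L_1=M/q,\qquad L_2=M^{2k+1}.
\]
For $n\ge2$, one has $L_1\le L_2\le q_n^{30k^2}$ and $q_n\le q_{n-1}^{11k}$. Therefore, for both amplifiers,
\begin{equation}\label{lam}
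\lambda\le q_{n-1}.
\end{equation}
If a letter $\tau$ is supported in $Q_{2/N}$, then $G^{-1}\tau G$ is a letter supported in $Q_{1/N}$.

\subsection{The noise}
Cut $Q$ into square {\it cells} of side $\zeta=M^{-2}$. To each cell $c$, attach a variable $\xi_c$. These variables are independent and uniform in $[0,1]$. On each cell $c\subset Q_{1/N}$, let $\nu$ be the homothetic copy of $[R_a]$, where $a=\xi_c\eta/(L_2\zeta)$. Elsewhere, let $\nu=\id$. Set
\[
\tau_P=\big[(t,r)\mapsto(t,r+\eta t/L_2)\big],\qquad P=(G_n^2)^{-1}\tau_PG_n^2,\qquad V_n=P\nu .
\]
The map $V_n$ is supported in $Q_{1/N}$. The point $V_nx$ depends only on the variable of the cell containing $x$. By \eqref{cut},
\begin{equation}\label{nu}
|\tau_P^{\pm1}|_k+|\nu^{\pm1}|_k\le\Lambda\zeta^{-k}/L_2=\Lambda/M .
\end{equation}
Let $\mu_n$ be the law of $(V_nx,V_n'x)$, where $x$ is uniform in $Q$ and $V_n'$ is an independent copy of $V_n$. Both marginals of $\mu_n$ are uniform. One has
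\begin{Le}\label{noise}
$\mu_n\{|r_1-r_2|<N^{-13}\}\le C/N$.
\end{Le}
\demo Outside a set of area $C/N$, the point $x$ is regular for $G_n^2$, lies in $Q_{5/N}$, and lies in the copy of $Q_{4/N}$ in its cell. Then $\nu x=x+(\xi_c\eta/L_2,0)$. Let $t'$ be the first coordinate of $G_n^2x$. Using \eqref{lin} twice, we get
\[
V_nx=x+\big(\xi_c\eta/L_2,\ \eta(t'+\eta\xi_c)\big).
\]
So $r_1-r_2=N^{-12}(\xi_c-\xi_c')$, and the lemma follows.\qed

\subsection{The change of coordinates}\label{sec:h}
We define a random element of $\mathcal G$ by
\[
h_n=\Omega\,h_*\,R_{1/2}\,g .
\]
Let us describe the factors.

\subsubsection{The map $g$}
Let $\kappa=(N')^{-13}$. Cut $Q$ into rows of height $\kappa$, and into columns of width $\kappa$. Shift each row cyclically in $t$, and then each column cyclically in $r$, by independent uniform amounts. Call this discontinuous map $g^*$. If $z_1$ and $z_2$ lie in different rows, their new abscissas are independent and uniform. If these fall in different columns, so are the new ordinates. Hence
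\begin{equation}\label{tv}
\text{the law of $(g^*z_1,g^*z_2)$ is within $\kappa$ of the uniform law}
\end{equation}
in total variation. We check
\begin{Le}\label{g}
For all values of the shifts, there is an area preserving diffeomorphism $g$, supported in $Q_{N^{-C}}$, that equals $g^*$ outside a set of area $C/N$ and satisfies $|g^{\pm1}|_{k+1}\le\Lambda$. It depends measurably on the shifts.
\end{Le}
\demo On $[-1,1]^2$, let $\varrho(x,y)=(x^{2N}+y^{2N})^{1/N}$. This function is even and homogeneous of degree two. So the nonzero orbits of its Hamiltonian flow have a common period $T\le4$, and the time $T/2$ map is $-\id$. Take $\psi$ with $\psi'=1$ on $[\frac2N,1-\frac2N]$, $\psi'=0$ outside $[\frac1N,1-\frac1N]$, and $\|\psi'\|_{C^k}\le C_kN^k$. The time $T/2$ map of $\psi(\varrho)$ equals $-\id$ outside a set of area $C/N$. It is the identity within $1/(2N)$ of the boundary. The derivatives of $\psi(\varrho)$ are bounded by powers of $N$, so, by Gronwall's lemma, those of this map are bounded by $\Lambda$. An affine change of variables gives such an approximate half-turn in any rectangle with sides at least $\kappa$.

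A cyclic shift of a row exchanges two rectangles. It is obtained by a half-turn of each of them, followed by a half-turn of the row. Use the approximate half-turns, omitting a rectangle if its length is less than $1/N$. Do this in all the rows, and then in all the columns.\qed

\subsubsection{The map $h_*$}
It is the time $\log(1/\eta)$ map of the Hamiltonian $\pm\chi_{3N'}\cdot(t-\frac12)(r-\frac12)$, the sign being chosen so that the $t$ direction is expanded at $o$. Again, $|h_*^{\pm1}|_{k+1}\le\Lambda$.

\subsubsection{The map $\Omega$}
Cut $[0,1]$ into $2N+1$ equal intervals. The {\it bands} are the concentric subintervals of relative length $1-1/N$. For each band $b$, let $0\le\psi_b\le1$ be equal to $1$ on $b$ and supported in the interior of its interval, with $\|\psi_b\|_{C^k}\le C_kN^{2k}$. Let the integers $\omega_b$ be independent and uniform in $\{0,\dots,q-1\}$. Set
\[
\Omega(t,r)=\Big(t+\sum_b\omega_b\psi_b(r),\,r\Big).
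\]
The derivatives of $\Omega^{\pm1}$ of orders at most $k+1$ are bounded by $\Lambda q$.

\subsubsection{Properties of $h_n$}
Apply \eqref{chain} first to $h_*R_{1/2}g$ and then to $\Omega$. By (P), we get
\begin{equation}\label{hconj}
|h_nwh_n^{-1}|_k\le\Lambda q^{k+1}|w|_k\ \text{ if }|w|_k\le1/q,\qquad {\rm Lip}(h_n^{-1})\le q^2 .
\end{equation}
For $z\in Q$, one has $0\le\lfloor h_nz\rfloor\le q$. Finally, let $\sigma_n(t,r)=(\alpha_nt,r)$ and
\begin{gather*}
Z=[-2J_{n+1},0]\times[1/N',1-1/N'],\\
\mathcal L(t,r)=\big(\tfrac12+\alpha t/\eta,\ \tfrac12+\eta(r-\tfrac12)\big).
\end{gather*}
By (P), $g$ is the identity on $\sigma_nZ$, and the flow defining $h_*$ is linear along the trajectories from $R_{1/2}\sigma_nZ$. Their end points lie over the central band $b$. So
\begin{equation}\label{aff}
h_n\sigma_n=R_{\omega_b}\mathcal L\quad\text{on }Z.
\end{equation}
From now on, all the random variables of all the levels are taken independent.

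\section{The construction of the diffeomorphism}\label{sec:con}
In this section and the next one, the random variables have arbitrary fixed values. We set $D_n=V_nh_n$.

\subsection{Admissible words}
At level $n$, call a letter $w$ {\it small} if $|w|_{k_n}\le\varepsilon_n$. Call it {\it amplified of type} $s\in\{1,2\}$ if $w=(G_n^s)^{-1}\tau G_n^s$, where $\tau$ is small and supported in $Q_{2/N_n}$. An {\it admissible word of level $n$} consists of $J_n$ letters in $\mathcal H$, each of which is given either as a small letter or as an amplified one. The main step is
\begin{Pro}\label{step}
Let $n\ge1$, and let $\mathbf w_{n+1}$ be an admissible word of level $n+1$. Let $F_n$ be its insertion for $\alpha=\alpha_n$. There is an admissible word $\mathbf w_n$ of level $n$ whose product satisfies
\begin{equation}\label{rec}
\hat F_n:=W_nR_{\alpha_n}=D_nF_nD_n^{-1},\qquad \big|\lfloor\hat F_nx\rfloor-\lfloor x\rfloor\big|\le1\quad(x\in\St).
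\end{equation}
For any $j\ge1$, if $\mathbf w_{n+1}$ stays bounded in $C^j$, so does $\mathbf w_n$.
\end{Pro}
First, we use this proposition to construct $f$. We prove it in section~\ref{sec:step}.

\subsection{The limit}
For $m\ge1$, let $\mathbf w^{[m]}_{m+1}$ consist of identity maps. Proposition~\ref{step} gives successively the words $\mathbf w^{[m]}_m,\dots,\mathbf w^{[m]}_1$. Fix $n$ and $j$, and pick $n'\ge n$ with $k_{n'}\ge j$. Being admissible, the words $\mathbf w_{n'}^{[m]}$ are bounded in $C^j$ uniformly in $m$. Hence, so are the words $\mathbf w_n^{[m]}$.

Along a subsequence of $m$, all the words thus converge in $C^\infty$. The limits consist of letters, as the letters built below are the identity on fixed neighborhoods of the relevant segments. Relation \eqref{rec} passes to the limit; for the inequality, see \eqref{final}. From now on, $F_n$, $\hat F_n$ and $\Sigma_n$ refer to the limit words. We let $f$ be the map of $\A$ induced by $F_0$, the insertion of $\mathbf w_1$ for $\alpha=\alpha_0$.

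Let us check point (1) of Theorem~\ref{main}. The maps $F_0^{[m]}$ equal $R_{\alpha_0}$ near the boundary, and $F_m^{[m]}=R_{\alpha_m}$. Suppose that $\hat F^{[m]}_{n+1}=BR_{\alpha_{n+1}}B^{-1}$ with $B\in\mathcal G$. By \eqref{ren}, the map $\Sigma_n^{[m]}B\sigma_n^{-1}$ commutes with $R_1$, belongs to $\mathcal G$, and conjugates $R_{\alpha_n}$ to $F_n^{[m]}$. With \eqref{rec}, a descending induction shows that $F_0^{[m]}$ is conjugate to $R_{\alpha_0}$ in $\mathcal G$.

\subsection{Proof of Proposition~\ref{step}}\label{sec:step}
Write $F_n=R_\alpha U_0U_1U_2$. Here $U_0$ is the product of the maps $\hat w_j$ over the small letters, and $U_s$ is their product over the amplified letters of type $s$. Note that
\begin{equation}\label{eps}
\alpha^{-k}\varepsilon_{n+1}\le M^kq_{n+1}^{-5k}\le M^{-4k}.
\end{equation}
The proof consists of three steps.

\smallskip\noindent{\bf 1.} We reproduce the amplifiers of level $n+1$. Let $\Delta$ be the affine map fixing $o$ with linear part ${\rm diag}(L_1,1/L_1)$. For the shears $X_a$ and $Y_a$ occurring in $G^s_{n+1}$, set
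\[
\tilde X_a=[\mathcal LX_a\mathcal L^{-1}],\qquad
\tilde Y_a=(G^1_n)^{-1}\,[\Delta\mathcal LY_a\mathcal L^{-1}\Delta^{-1}]\,G^1_n .
\]
The two shears in brackets have the profiles
\[
\frac\alpha\eta\,s_a\Big(\frac12+\frac{r-1/2}\eta\Big)\quad\text{and}\quad
\frac\eta{L_1}\,s_a\Big(\frac{\eta(t-1/2)}{L_1\alpha}\Big).
\]
By \eqref{lam} at level $n+1$, one has $\|s_a\|_{C^k}\le\Lambda q^k$. Also, $L_1\alpha\ge1/q$. So, by \eqref{cut}, the norms $|\cdot|_k$ of both brackets and of their inverses are at most $\Lambda q^{2k+1}/M\le\varepsilon_n$. Thus $\tilde X_a^{\pm1}$ is small, and $\tilde Y_a^{\pm1}$ is amplified of type $1$.

Let $Z^+=[-2J_{n+1}-1,1]\times[0,1]$. By (P), $\mathcal LZ^+$ lies in the rectangle $o+[-\eta/L_1,\eta/L_1]\times[-\eta,\eta]$. On this rectangle, $G_n^1=\Delta$ by \eqref{lin}. The rectangle and its image lie in $Q_{3/N}$. So $\tilde Y_a\mathcal Lz=\mathcal LY_az$ whenever $z$ and $Y_az$ lie in $Z^+$. The same holds for $X_a$.

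Let $\tilde G^s$ be obtained from the product defining $G^s_{n+1}$ by putting a tilde on each shear. By Lemma~\ref{amp}, the trajectories starting in $Z$ stay in $Z^+$. Therefore,
\begin{equation}\label{copy}
\tilde G^s\mathcal L=\mathcal LG^s_{n+1}\quad\text{on }Z .
\end{equation}

\smallskip\noindent{\bf 2.} We reproduce the amplified letters. Let $w_j=(G^s_{n+1})^{-1}\tau_jG^s_{n+1}$ be of type $s$. Conjugate the restriction of $\tau_j$ to $Q$ by $\mathcal LR_{e_j}$. Let $\gamma_s$ be the product of these maps over all the letters of type $s$; their supports are disjoint. By \eqref{eps}, $|\gamma_s|_k\le\Lambda M^{-4k}$, so $\gamma_s$ is a small letter.

The support of $w_j$ in $Q$, translated by $R_{e_j}$, lies in $Z$. Moreover, $G^s_{n+1}$ commutes with $R_{e_j}$. So, by \eqref{copy}, $(\tilde G^s)^{-1}$ maps the support of $\gamma_s$ onto the union of the images of these supports under $\mathcal L$. Using \eqref{copy} and \eqref{aff}, we get $(\tilde G^s)^{-1}\gamma_s\tilde G^s=h_nU_sh_n^{-1}$ on the whole of $\St$. Hence
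\[
\Gamma:=h_nU_1U_2h_n^{-1}
\]
is a product of $16\ell_{n+1}+2$ small or amplified letters of level $n$. It is supported in $Q_{1/N}$.

\smallskip\noindent{\bf 3.} We treat the remaining factors. Take $b\in C_c^\infty(0,1)$ with $b=1$ on $[1/N,1-1/N]$, $\int b=0$ and $\|b\|_{C^k}\le\Lambda$. Set
\[
v(t,r)=(t-\alpha b(r),r),\qquad E=vR_\alpha,\qquad u=h_nR_\alpha U_0h_n^{-1}E^{-1}.
\]
One has $v,U_0\in\mathcal H$. As $\mathcal G/\mathcal H$ is abelian, $u\in\mathcal H$. By \eqref{eps}, $|R_\alpha U_0|_k\le C_k/M$. So \eqref{hconj} and \eqref{chain} give
\[
|u|_k+|v|_k\le\Lambda q^{k+1}/M .
\]
By Lemma~\ref{frag} and (P), $u=u''u'$ and $v=v''v'$ with four small letters. We define $\mathbf w_n$ by the factorization
\[
W_n=P\,\nu\,u''\,u'\,\Gamma\,\nu^{-1}\,P^{-1}\,v''\,v' .
\]
It has $J_n$ letters, and it is admissible by \eqref{nu}. The map $E$ is the identity for $1/N\le r\le1-1/N$, so it commutes with $V_n$ and $\Gamma$. Thus
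\begin{equation}\label{final}
W_nR_\alpha=V_n\,(uE)\,\Gamma\,V_n^{-1}=D_nF_nD_n^{-1}.
\end{equation}
Here $V_n$ and $\Gamma$ preserve $\lfloor x\rfloor$, and $uE$ moves points by less than $1/2$. This proves \eqref{rec}. Only the letters $\gamma_1,\gamma_2,u',u''$ depend on $\mathbf w_{n+1}$. Their definitions and Lemma~\ref{frag} give the last statement.\qed

\section{The towers}\label{sec:tow}
\subsection{The tower of level $n$}
Set $D_0=\id$ and $\hat F_0=F_0$. Let $\Pi_0:\St\to\A$ be the projection, and let $\Pi_{n+1}=\Pi_nD_n\Sigma_n$. Each $\Pi_n$ is a surjective local diffeomorphism with Jacobian $\beta_n$. One has
\begin{Le}\label{code}
The equality $f^m\Pi_nx=\Pi_nx'$ holds if and only if there are integers $a,b$ such that $x'=\hat F_n^aR_bx$ and $m=aq_n+bq_{n-1}$.
\end{Le}
\demo This is clear for $n=0$. By \eqref{ren} and \eqref{rec}, $D_n\Sigma_n$ conjugates $\hat F_{n+1}^aR_b$ to $\hat F_n^{aM_n+b}R_{-a}$. The map $(a,b)\mapsto(aM_n+b,-a)$ is a bijection of $\Z^2$, and $(aM_n+b)q_n-aq_{n-1}=aq_{n+1}+bq_n$.\qed

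\medskip
For $n\ge1$, let $H_n=q_n-q_{n-1}$. Suppose that $\lfloor x\rfloor=\lfloor x'\rfloor$ in Lemma~\ref{code}. Then \eqref{rec} gives $|b|\le|a|$. So either $a=b=0$, or $|m|\ge H_n$. Taking $x=x'$ and letting $n\to\infty$, we get point (2) of Theorem~\ref{main}. We also see that
\[
\iota_n(x,i)=f^i\Pi_nx,\qquad (x,i)\in B_n:=Q\times\{0,\dots,H_n-1\},
\]
is injective. We endow $B_n$ with $\beta_n$ times the product of the area and the counting measure. Then $\iota_n$ preserves the measure. By \eqref{beta} and (P), the mass of $B_n$ is at least $1-q_{n-1}/q_n\ge1-N_n^{-2}$.

\subsection{The passage to the next tower}
Let $y\in Q$, and let $j$ be an integer with $2q\le j\le M-2q$. Write
\begin{equation}\label{xj}
h_n\sigma_nR_jy=R_wx,\qquad x\in Q,\quad w\in\{0,\dots,q\}.
\end{equation}
Let $O_n$ be the set of the points $x$ so obtained. Each of them comes from a single pair $(y,j)$. The area of $Q\setminus O_n$ is at most $5q/M\le N^{-2}$. For $x\in O_n$ and $0\le i<H_n$, set
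\[
\pi_n(x,i)=(y,\ jq_n-wq_{n-1}+i)\in B_{n+1}.
\]
By Lemma~\ref{ins}, $\Sigma_nR_jy=\sigma_nR_jy$. So Lemma~\ref{code} gives
\[
f^{jq_n}\Pi_{n+1}y=\Pi_{n+1}R_jy=\Pi_nR_wV_nx=f^{wq_{n-1}}\Pi_nV_nx ,
\]
that is,
\begin{equation}\label{trans}
\iota_{n+1}\pi_n(x,i)=\iota_n(V_nx,i).
\end{equation}
In particular, $\pi_n$ is injective and preserves the measure. Note that it depends only on $h_n$.

For a function $\Psi$ on $B_n$, let $S_n\Psi$ be equal to $\Psi\circ\pi_n^{-1}$ on the image of $\pi_n$, and to zero on the rest of $B_{n+1}$.

\section{The spectrum}\label{sec:sp}
\subsection{The two main estimates}
For $\Phi\in L^2(B_n)$ and $\theta\in\T$, set
\[
\hat\Phi(x,\theta)=\sum_{l=0}^{H_n-1}\Phi(x,l)e^{-2\pi il\theta},\qquad
p_n[\Phi](\theta)=\beta_n\int_Q|\hat\Phi(x,\theta)|^2dx .
\]
Then $\|p_n[\Phi]\|_1=\|\Phi\|_2^2$ and
\begin{equation}\label{cont}
\|p_n[\Phi]-p_n[\Phi']\|_1\le\|\Phi-\Phi'\|_2\,\|\Phi+\Phi'\|_2 .
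\end{equation}
We write $\Phi V_n$ for the function $\Phi(V_nx,i)$. Let $A_n\Phi$ be its expectation with respect to the noise of level $n$. We prove
\begin{Pro}\label{interf}
Fix $h_n$ and a function $\Phi$ on $B_n$ with $|\Phi|\le2$. Averaging over the noise of level $n$, one has
\[
\E\,\big\|p_{n+1}[S_n(\Phi V_n)]-p_n[\Phi]\big\|_1\le2\|A_n\Phi\|_2^2+C/N_n .
\]
\end{Pro}
\begin{Pro}\label{mean}
Fix a function $\Psi$ on $B_n$ of mean zero with $|\Psi|\le2$. Averaging over $h_n$, one has
\[
\E\,\|A_{n+1}S_n\Psi\|_2^2\le C/N_n .
\]
\end{Pro}
These results are proved in sections~\ref{sec:p1} and~\ref{sec:p2}. First, we derive point (3) of Theorem~\ref{main} from them.

\subsection{Absolute continuity}
Let $\mathcal K_m$ be the set of functions on $B_m$ of mean zero that are bounded by $1$. It does not depend on the random variables. Pick $\Phi_m\in\mathcal K_m$. For $n\ge m$, set
\[
\Phi_{n+1}=S_n(\Phi_nV_n)-c_n ,
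\]
where the constant $c_n$ makes the mean zero. As $|c_n|\le2N_n^{-2}\|\Phi_n\|_\infty$, one has $|\Phi_n|\le2$ for all $n$. The function $\Phi_n$ depends only on the random variables of the levels below $n$.

Let $\phi_n\in L^2_0(\A)$ be $\Phi_n\circ\iota_n^{-1}$, extended by zero. By \eqref{trans}, $\|\phi_{n+1}-\phi_n\|_2\le C/N_n$. So $\phi_n$ converges to some $\phi\in L_0^2(\A)$, which depends linearly on $\Phi_m$, and
\begin{equation}\label{close}
\|\phi-\phi_m\|_2\le C\delta_m,\qquad\text{where }\ \delta_m=\sum_{n\ge m}1/N_n\to0 .
\end{equation}
The function $\Phi_nV_n$ has mean zero and is independent of $h_n$. So Proposition~\ref{mean} gives $\E\|A_n\Phi_n\|_2^2\le C/N_n$ for all $n>m$. By Proposition~\ref{interf} and \eqref{cont},
\begin{equation}\label{sum}
\E\sum_{n\ge m}\big\|p_{n+1}[\Phi_{n+1}]-p_n[\Phi_n]\big\|_1\le2\|A_m\Phi_m\|_2^2+C\delta_m .
\end{equation}
Hence, almost surely, $p_n[\Phi_n]$ converges in $L^1(\T)$ to some function $p$. As $f$ maps each floor of the tower to the next one, for fixed $l\in\Z$,
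\[
\langle\phi_n\circ f^l,\phi_n\rangle=\int_\T e^{2\pi il\theta}p_n[\Phi_n](\theta)\,d\theta+O(|l|\beta_n).
\]
Letting $n\to\infty$, we see that the spectral measure of $\phi$ is $p(\theta)d\theta$. The events used here involve only the maps $h_n$ and $V_n$, so the choice of a subsequence in section~\ref{sec:con} plays no role.

For each $m$, fix a countable $L^2$-dense subset of $\mathcal K_m$. Almost surely, the above conclusion holds for all the elements of all these subsets. Let $\psi\in L^2_0(\A)$ satisfy $|\psi|\le1/2$. After subtracting its mean, $\psi\circ\iota_m$ belongs to $\mathcal K_m$. The mass of $B_m$ tends to $1$. So, by \eqref{close}, $\psi$ is a limit of functions with absolutely continuous spectral measures. Such functions form a closed subspace. Thus, almost surely, the spectrum of $f$ on $L^2_0(\A)$ is purely absolutely continuous.

\subsection{The multiplicity}
Fix $d\ge1$. Let $u_l(t,r)=e^{2\pi ilr}$. One has
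\[
\int_Q|\E\,u_l(V_mx)|^2dx=\int e^{2\pi il(r_1-r_2)}d\mu_m .
\]
The Ces\`aro means of these nonnegative numbers over $l\ge1$ tend to $\mu_m\{r_1=r_2\}$. By Lemma~\ref{noise}, infinitely many of them are at most $C/N_m$. Choose distinct such integers $l(a,i)$ for $1\le a\le d$ and $0\le i<H_m$. Set $\Phi_m^a(x,i)=u_{l(a,i)}(x)$. Then $\Phi^a_m\in\mathcal K_m$ and, for all complex numbers $z_a$,
\[
\|A_m\Phi_m^a\|_2^2\le C/N_m,\qquad p_m\Big[\sum_az_a\Phi_m^a\Big]=\beta_mH_m\sum_a|z_a|^2 .
\]
Let $\phi^1,\dots,\phi^d$ be the corresponding limit functions. Let $\mathbf p_m(\theta)$ be the $d\times d$ matrix of the densities of their joint spectral measures. Apply \eqref{sum} to the functions $(\Phi_m^a+z\Phi_m^b)/2$ with $z^4=1$. By polarization,
\[
\E\int_\T\|\mathbf p_m(\theta)-I_d\|\,d\theta\le Cd^2\delta_m .
\]
By Fatou's lemma, almost surely, this integral tends to zero along a subsequence of $m$. The set where $\mathbf p_m$ has rank $d$ then has measure tending to $1$.

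In the spectral representation, $\mathbf p_m(\theta)$ is the Gram matrix of $d$ vectors of the fiber over $\theta$. So the multiplicity is at least $d$ at Lebesgue almost every point of $\T$. As $d$ is arbitrary, $f$ almost surely has countable Lebesgue spectrum. To complete the proof of Theorem~\ref{main}, it remains to check the two propositions.

\subsection{Proof of Proposition~\ref{interf}}\label{sec:p1}
Let $\Psi=\Phi V_n$, $\Xi=\Psi-A_n\Phi$ and $p=p_{n+1}[S_n\Psi]$.

\smallskip\noindent{\bf 1.} We compute $\E p$. As $\E\,\Xi=0$, one has
\[
\E p=p_{n+1}[S_nA_n\Phi]+\E\,p_{n+1}[S_n\Xi].
\]
For $y\in Q$, denote the points defined in \eqref{xj} by $x_j$. The function $\widehat{S_n\Xi}(y,\theta)$ is a sum of the terms $\hat\Xi(x_j,\theta)$, multiplied by numbers of modulus one that do not depend on the noise. By \eqref{hconj}, the points $x_j$ are at mutual distances at least $\alpha/q^2>2\zeta$. So they lie in different cells, and the terms are independent and centered. Integrating over $y$, we get
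\[
\E\,p_{n+1}[S_n\Xi]=\E\,p_n[1_{O_n}\Xi]=\E\,p_n[1_{O_n}\Psi]-p_n[1_{O_n}A_n\Phi].
\]
As $V_n$ preserves the area,
\[
p_n[\Phi]=p_n[\Psi]=p_n[1_{O_n}\Psi]+p_n[1_{Q\setminus O_n}\Psi].
\]
These identities imply that $\|\E p-p_n[\Phi]\|_1\le2\|A_n\Phi\|_2^2+4N^{-2}$.

\smallskip\noindent{\bf 2.} We estimate $p-\E p$. The Fourier coefficients of $p$ are the numbers
\[
\beta_{n+1}\sum_I\int_QS_n\Psi(y,I+l)\,\overline{S_n\Psi(y,I)}\,dy,\qquad|l|<H_{n+1}\le M^2 .
\]
Changing one variable $\xi_c$ changes $S_n\Psi$ only on a set of measure at most $\zeta^2$. So it changes each coefficient by at most $C\zeta^2$. By the Efron--Stein inequality~\cite{ES}, a function of $K$ independent variables, each of which changes it by at most $\delta$, has variance at most $K\delta^2$. Here $K\le\zeta^{-2}$, so each coefficient has variance at most $C\zeta^2=CM^{-4}$. By Parseval's identity, $\E\|p-\E p\|_2^2\le CM^{-2}$. With step 1, this proves the proposition.\qed

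\subsection{Proof of Proposition~\ref{mean}}\label{sec:p2}
By the definition of $\mu_{n+1}$,
\[
\|A_{n+1}S_n\Psi\|_2^2=\beta_{n+1}\sum_I\int S_n\Psi(y_1,I)\,\overline{S_n\Psi(y_2,I)}\,d\mu_{n+1}(y_1,y_2).
\]
Let $(y_1,y_2)$ have the law $\mu_{n+1}$. Let $I$ be uniform among the integers in $[2q^2,(M-3q)q]$; the other values of $I$ contribute $O(q/M)$. Take these variables independent of each other and of $h_n$. It suffices to show that
\begin{equation}\label{goal}
\E\big[S_n\Psi(y_1,I)\,\overline{S_n\Psi(y_2,I)}\big]=O(1/N).
\end{equation}

\smallskip\noindent{\bf 1.} For $1\le w\le q-1$, write $I+wq_{n-1}=j(w)q+i(w)$ with $0\le i(w)<q$. Then $2q\le j(w)\le M-2q$. Given $w_1$ and $w_2$ in this range, set
\[
z_a=\sigma_nR_{j(w_a)}y_a,\qquad x_a=h_*R_{1/2}\,g^*z_a\bmod1,\qquad a=1,2 .
\]
The number $j(w_a)$ takes each value for at most $q$ values of $I$. So the law of $z_a$ has a density bounded by $2$. By Lemma~\ref{noise} at level $n+1$, the points $z_1$ and $z_2$ lie in different rows with probability $1-O(1/N)$. This event depends only on $(y_1,y_2)$. When it holds, \eqref{tv} shows that the law of $(x_1,x_2)$, given $(y_1,y_2,I)$, is within $\kappa$ of the uniform law.

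\smallskip\noindent{\bf 2.} Let $\mathcal E(w_1,w_2)$ be the event that
\begin{itemize}
\item $gz_a=g^*z_a$ and $i(w_a)<H_n$ for $a=1,2$;
\item the ordinates of $x_1$ and $x_2$ lie in two different bands.
\end{itemize}
It does not involve the integers $\omega_b$. As $q_{n-1}$ and $q$ are coprime, $i(w)$ takes every value but one in $\{0,\dots,q-1\}$ exactly once. So Lemma~\ref{g} and step 1 give
\begin{equation}\label{mass}
q^{-2}\sum_{w_1,w_2}\mathbb P\big(\mathcal E(w_1,w_2)\big)\ge1-C/N .
\end{equation}
Let $\mathcal E'(w_1,w_2)$ be the part of $\mathcal E(w_1,w_2)$ where $\lfloor h_nz_a\rfloor=w_a$ for $a=1,2$. One has $\lfloor h_*R_{1/2}gz_a\rfloor\in\{0,1\}$. So this condition prescribes values in $\{0,\dots,q-1\}$ for two different variables $\omega_b$. Given all the other variables, it has probability $q^{-2}$.

On $\mathcal E'(w_1,w_2)$, one has $\pi_n(x_a,i(w_a))=(y_a,I)$. The map $\pi_n$ is injective, and $x$ determines $w$ in \eqref{xj}. So the events $\mathcal E'(w_1,w_2)$ are pairwise disjoint. By \eqref{mass}, their union has probability at least $1-C/N$.

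\smallskip\noindent{\bf 3.} Extend $\Psi$ by zero for $H_n\le i<q$. By step 2, up to $O(1/N)$, the left hand side of \eqref{goal} equals
\[
q^{-2}\sum_{w_1,w_2}\E\Big[1_{\mathcal E(w_1,w_2)}\,\Psi(x_1,i(w_1))\,\overline{\Psi(x_2,i(w_2))}\Big].
\]
By \eqref{mass}, we may drop the indicator. By step 1, we may then replace $(x_1,x_2)$ by an independent uniform pair. Each change costs $O(1/N)$. We are left with
\[
\E\,\Big|\frac1q\sum_{w=1}^{q-1}\int_Q\Psi(x,i(w))\,dx\Big|^2 .
\]
As $\Psi$ has mean zero and $i(w)$ misses a single value, this is at most $4q^{-2}$. This proves \eqref{goal}. The proofs of Proposition~\ref{mean} and Theorem~\ref{main} are complete.\qed

\end{document}
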